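# The planar network flow from arbitrary finite networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ilmanen, Neves and Schulze constructed the network flow for a short time from networks with bounded curvature and distinct tangents at each junction. We remove both hypotheses and continue the flow for all time. We prove that tangent flows have multiplicity one wherever the network is locally free of cycles, and that singular times of a piecewise smooth flow cannot accumulate before an enclosed region disappears.

## 1. Introduction

### Definitions

A *network* is a closed set Γ ⊂ ℝ² that is a finite embedded graph with locally rectifiable edges and no vertex of order one. Components without vertices are allowed. Outside some ball, Γ is empty or consists of smooth graphs of bounded curvature, asymptotic to pairwise disjoint half-lines. Thus cusps, spirals, tangential junctions of any order and non-C¹ edges are all allowed.

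The components of ℝ²∖Γ are the *faces*. We write A(Γ) for the least area of a bounded face, with A = ∞ if there is none.

A network is *regular* if its edges are smooth and its vertices are triple junctions with 120° angles. It is *semiregular* if its edges are locally W^{2,2} and each vertex is such a junction or a *cross*, where four edges meet at angles 60°, 120°, 60°, 120°.

A *regular flow* is a smooth family of regular networks moving by curvature. A *semiregular flow* is a family of semiregular networks such that H¹⌞Γ_t is a weakly continuous Brakke flow which is a regular flow near every space-time point other than a cross. It is *tame* if crosses occur only at a locally finite set of times and each is a *flip*. A flip is the standard transition in which an edge shrinks to a point and a new edge opens transversally; see §2. On compact time intervals, flows are understood to have bounded length ratios and ends uniformly C¹-asymptotic to fixed half-lines.

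### Previous results

- Ilmanen, Neves and Schulze [INS, Theorem 1.1] obtained a connected regular flow, for a short time, from any connected network with bounded curvature and distinct tangents at each vertex. Lira, Mazzeo, Pluda and Sáez [LMPS] gave a finer construction, again for non-tangential C² data. Gößwein, Menzel and Pluda [GMP] treat Sobolev data that already satisfy the 120° condition.
- Continuation past the first singularity has been conditional on the multiplicity-one conjecture, even for trees [MNPS, MNP2]. That conjecture was known for at most two triple junctions [MNP1]. Even granting it, singular times might accumulate. Novaga and Sciaraffia [NS] excluded this for doubly symmetric networks with two junctions.
- Kim and Tonegawa [KT1] construct global Brakke flows from rectifiable sets; see also [ST]. At *almost every* time these consist of W^{2,2} curves meeting at 0°, 60° or 120° [KT2]. Tangencies, higher multiplicity and junctions of higher order are not excluded.

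### New results

We say that a flow *starts from* Γ₀ if Γ_t → Γ₀ as t ↓ 0, both as varifolds and in Hausdorff distance.

**Theorem A.** From every network Γ₀ there starts a regular flow (Γ_t)_{0<t<T}. If all vertices of Γ₀ have order at most three, Γ_t is homeomorphic to Γ₀.

**Theorem B.**

1. Every regular or tame flow, including those of [INS, LMPS] in our setting, extends as a tame flow until the area of a face tends to zero. If this never happens, as for trees, it extends for all time.
2. Let (Γ_t)_{t<t₀} be tame, and suppose some ball about x₀ contains no cycle of Γ_t for t near t₀. Then every nonzero tangent flow at (x₀,t₀) is, at negative times, a static line, 120° triod or cross, with multiplicity one.

**Theorem C.** Let Γ₀ be a connected network with N bounded faces, and let δ > 0. There are times 0 = T₀ < T₁ < … < T_m < T_{m+1} = ∞, with m ≤ N, and a Brakke flow starting from Γ₀ with the following properties.

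1. On each (T_i, T_{i+1}) it is a connected, possibly empty, semiregular flow. It is tame on (T_i+δ, T_{i+1}).
2. The faces of Γ₀ move continuously in L¹_loc for t ≥ 0. No faces are created, split or merged.
3. T₁, …, T_m are exactly the times at which the area of a face reaches zero. Moreover T₁ ≥ A(Γ₀)/2π.

**What is not proved.** In Theorem A, vertices of order at least four are pulled apart, which may disconnect the network. Theorem C preserves connectedness, but we do not exclude persistent crosses in the intervals (T_i, T_i+δ]. We do not analyse tangent flows at a vanishing face, or exclude that flips accumulate at its vanishing time. The rates in [INS], such as |k| ≤ C/√t, are not claimed for rough data. Fixed endpoints, and two ends asymptotic to the same half-line, are not treated.

## 2. Preliminaries

We write s, τ, ν, k for arclength, tangent, normal and curvature, with τ_s = kν. Length ratios are bounded by Λ if H¹(Γ∩B_r(x)) ≤ Λr for all balls. Constants may depend on Λ. We use the parabolic balls P_r(x,t) = B_r(x) × (t−r², t+r²).

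**Flips.** Let 𝖷 be the union of the four rays at polar angles ±60°, ±120°. An *H-tree* in a ball is a regular tree with two vertices, a middle edge and four arms reaching the boundary. Suppose the arms end near the rays of 𝖷. The tree is *open* if the upper arms meet at one vertex P⁺ and the lower arms at the other vertex P⁻.

On an open H-tree, define a continuous real function θ, up to an additive multiple of 2π, as follows.

- On the NE, NW, SW and SE arms, θ is the angle of the outward tangent minus 30°, 150°, 210° and 330° respectively.
- On the middle edge, oriented towards P⁺, θ is the tangent angle minus 90°.

Consider a cross at (x_*,t_*), rotated to be tangent to 𝖷. It is a *flip* if the following hold in a small ball.

- For t ≠ t_* near t_*, the network is an H-tree whose vertices tend to x_* as t → t_*.
- For t < t_*, the middle edge separates the upper and lower sectors.
- For t > t_*, the tree is open, and limsup |θ| ≤ π/6 as (x,t) → (x_*,t_*).

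Flips preserve the faces, connectedness and the number of edges.

We use the compactness theorems for integral varifolds and Brakke flows, and the following standard facts.

**(F1) Integral identities.** Tame flows satisfy

d/dt ∫ζ ds = ∫(−k²ζ + k ν·∇ζ) ds  (1)

and Huisken's monotonicity identity [INS, §3]. Both hold in integrated form across flips, since the measures are continuous.

Hence a bound H¹(Γ₀∩B_r(x)) ≤ C(1+r) gives local bounds for ∬k², and length ratio bounds for t ≥ t₁ > 0. Faces are uniformly ½-Hölder in time in L¹_loc. By Gauss–Bonnet, the area of a bounded face is Lipschitz in t, with derivative at least −2π. Comparison with shrinking circles keeps Γ_t within √(2t) of Γ₀.

**(F2) Local regularity** [INS, Theorem 1.3 and Remarks 1.4]. Suppose the Gaussian density ratios, centred in a parabolic ball and up to a fixed scale, stay a fixed amount below √(2π/e) ≈ 1.5203. Then, in a smaller ball, k and its derivatives are bounded and edge lengths are bounded below. This applies to tame flows, because crosses have density at least 2. In particular, tame flows converging to a Brakke flow converge smoothly, with multiplicity one, near every point of density at most 3/2.

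**(F3) Pseudolocality** [INS, Theorem 1.5 and Remarks 1.6]. For each η > 0 there are ε, c > 0 with the following property. Suppose x ∈ Γ₀ and Γ₀∩B_r(x) is a graph of slope at most ε. Then for t ≤ c²r², Γ_t∩B_{cr}(x) is a graph of slope at most η and height at most ηcr. The estimates of [EH] then bound k and its derivatives for t > 0.

The flow need only be defined in B_r(x). The statement applies to tame flows because its proof bounds the Gaussian ratios by a number close to 1, which excludes vertices.

This also controls the ends. Far out, (F3) applies for a fixed time step, and comparison with large circles preserves the asymptotic half-lines. By iteration, uniform asymptotics of the initial data persist on every bounded time interval.

**(F4) Existence** [MNT; GMP; MNPS; INS, §7]. A regular network has a regular flow for a short time. The flow is smooth up to t = 0 if the compatibility conditions of all orders hold at the vertices. They hold at vertices of a slice of a smooth flow, and at junctions of straight segments. All vertices to which we apply (F4) are of these two kinds.

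## 3. A sheeting theorem

**Lemma 1.** There is η > 0 such that the following hold whenever Γ is regular and κ := ∫_{Γ∩B₁}|k| ≤ η.

(a) From each vertex in B₁, and for each unit vector e, there is a path in Γ to ∂B₁ along which τ·e ≥ 0.49.

(b) If B_η contains a vertex, only one component of Γ∩B₁ meets B_η.

(c) If B_{1/2} contains no vertex and λ < 1/2, the tangent lines at any two points of Γ∩B_λ make an angle at most C(λ+κ).

*Proof.* (a) At each vertex choose an outgoing edge with τ·e ≥ 1/2. Along that edge τ changes by at most η. Since x·e increases, the path reaches ∂B₁.

(b) By (a), the component of the vertex reaches every 130° arc of ∂B₁. Any other component K therefore has all its ends in one arc of at most 130°. So for some e, all its ends satisfy x·e ≤ −cos 65°. If K met B_η, we could leave such a point in a direction with τ·e ≥ 0 and continue as in (a). This would produce an end with x·e ≥ −Cη, a contradiction.

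(c) The relevant components of Γ∩B_{1/2} are Cκ-close to chords that meet B_λ. If the angle were larger, two of them would cross. ∎

For a space-time point X, define the scale-invariant dissipation and tilt

𝒟(X,r) = r⁻¹ ∬_{P_r(X)} k² ds dt,  𝒯(X,r) = r⁻³ inf_{|e|=1} ∬_{P_r(X)} (τ·e)² ds dt.

We will use the following observation repeatedly.

**(O)** Suppose tame flows with bounded length ratios satisfy ∬_{P₁}k² → 0. By (1), a subsequence of the length measures converges in B₁, uniformly in t, to a time-independent measure. By Allard's compactness theorem, this is the mass of a stationary integral varifold V. The slices converge to V as varifolds along any times at which ∫k² → 0. Thus the space-time tilt integrals are bounded, in the limit, by those of V over closed balls.

**Proposition 2 (sheeting).** There is ε = ε(Λ) > 0 such that the following holds for tame flows defined on the time interval of P_r(X). If 𝒟(X,r) + 𝒯(X,r) ≤ ε, then P_{r/2}(X) contains no vertex, and |∂_s^m k| ≤ C_m r^{−1−m} in P_{r/4}(X).

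*Proof. Step 1.* There are λ ∈ (0,1/4) and ε₁ > 0 such that

𝒯(Y,ρ) ≤ 1/10 and 𝒟(Y,ρ) ≤ ε₁ imply 𝒯(Y,λρ) ≤ 1/10.  (2)

Take Y = 0, ρ = 1 and a sequence of flows with 𝒯 ≤ 1/10 and 𝒟 → 0. Consider a regular time at which ∫_{B₁}|k| ≤ η and B_{1/2} contains a vertex. Lemma 1(a) gives ∫(τ·e)² ≥ 0.49²/2 > 1/10 for every e. Such times therefore fill at most half of (−1,1).

So we can choose times at which ∫k² → 0 and B_{1/2} contains no vertex. By Lemma 1(c), the varifold V of (O) has all its tangent lines in B_{2λ} within Cλ of one line. Hence limsup 𝒯(0,λ) ≤ CΛλ². Fixing λ small proves (2).

*Step 2.* Let X = 0 and r = 1, and let Y ∈ P_{3/4} be a triple junction. Then 𝒯(Y,1/4) ≤ 64ε ≤ 1/10, whereas 𝒯(Y,ρ) → 3 as ρ → 0. By (2), some ρ ≤ 1/4 satisfies

∬_{P_ρ(Y)} k² > ε₁ρ.

By Vitali's lemma, the triple junctions in P_{3/4} are covered by parabolic balls whose radii sum to at most 5ε/ε₁.

A vertex in P_{1/2} can be followed continuously backwards in time, through finitely many flips, until it leaves P_{3/4}. Along this path the parabolic distance from 0 takes every value in (1/2,3/4). Therefore 1/4 ≤ 10ε/ε₁, which is false for small ε.

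*Step 3.* In P_{1/2} we now have a curve shortening flow, which we parametrize by normal motion. Fix a point (x,t) of the flow in P_{1/4}. Put a = 1/32, and let b ≤ 1/16 be a small constant, fixed before ε. Let α be the arc of length 2a centred at x, or the whole component if that is a closed curve of length at most 2a.

Follow α back to times t′ ≥ t−b, as long as it stays in B_{1/2}. Set q = ∫_{t′}^t k² along each trajectory. The length element at time t′ is e^q ds, so

∫_α (e^q − 1) ds ≤ ε.

In particular, the length stays below 2a+ε.

If α is closed, its earlier convex hulls contain x, so it stays in B_{1/2}. Then ∬k² ≥ 4π²b/(2a+ε), which is impossible for small ε.

So α is an arc. Each of its outer quarters contains a point with q ≤ 2ε/a, and such a point moves by at most √(qb) = O(√ε). Hence α stays in B_{1/2} throughout [t−b,t]. Trim α at two such points.

At some t′ ∈ (t−b, t−b/2), the trimmed arc has total curvature o(1) as ε → 0. Afterwards its length decreases and its endpoints move by o(1). So it stays within o(1) of a segment, and x is at distance at least a/2−o(1) from both endpoints.

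The trimmed arc is therefore a proper flow in B_{a/4}(x) × [t′,t]. It starts as a graph of slope o(1) passing within o(1) of x. Applying (F3) to this arc alone gives the estimates at (x,t). ∎

## 4. Limits have no multiple edges

We consider the following situation.

**(S)** Γ^j_t are tame flows on a bounded interval (a,b), converging to a Brakke flow μ_t. Their numbers of edges and their length ratios are uniformly bounded. Their ends are uniformly asymptotic to fixed disjoint half-lines. Finally, inf_{j,t} A(Γ^j_t) > 0.

**Proposition 3.** Under (S), μ_t has multiplicity one for almost every t.

*Proof.* It suffices to work in a large ball B. After passing to a subsequence, the measures (∫_{Γ^j_t∩B}k²)dt converge to a locally finite measure m. Almost every t has these three properties:

- every Γ^j_t is regular;
- liminf_j ∫_{Γ^j_t∩B}k² < ∞;
- m([t−r², t+r²]) = O(r²).

Fix such a t. Along a further subsequence, ∫k² is bounded and each edge converges either to a point or, in C¹, to a unit-speed curve.

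Let x be an interior point of a limit curve. The total curvature in B_r(x) is O(√r). For small r, one component of Γ^j_t∩B_r(x) is a vertex-free arc passing within o(1) of x. By Lemma 1(b), *no vertices converge to x*.

So near x the networks consist of disjoint arcs, and all limit arcs through x are mutually tangent. Also limsup_j 𝒟((x,t),r) = O(r). By (O), limsup_j 𝒯((x,t),r) → 0 as r → 0. Proposition 2 shows that the arcs converge smoothly, as ordered graphs, near (x,t). By the strong maximum principle, *all limit arcs through x coincide near x*.

Thus two limit curves that meet at interior points coincide for as long as both are defined. Since neither can end at an interior point of the other, they coincide entirely.

The same argument excludes self-contact of a limit curve γ at interior parameters. An identity γ(s) = γ(c−s) would force γ′(c/2) = 0. A nontrivial identity γ(s) = γ(s+c) would make an endpoint an interior point, or make γ a multiple cover of a closed curve. The latter is impossible, because embedded closed curves have turning number ±1.

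Suppose two different edges have the same limit curve. They are bounded, because the ends are disjoint. If they have endpoints, Lemma 1(b) joins corresponding endpoints by paths in Γ^j_t whose diameters tend to zero. The two edges and these paths form a nonzero mod 2 cycle. Its mod 2 winding number about any point off the limit curve is eventually zero. So it bounds a nonempty union of faces whose area tends to zero, contrary to (S). ∎

By the strong maximum principle, we obtain:

**(∗)** Wherever the Γ^j converge smoothly in space-time as a union of sheets, distinct sheets have disjoint limits.

For a constant sequence, (∗) holds without any assumption on areas.

## 5. Tangent flows

For a regular network put

G = (4π)^{−1/2}e^{−|x|²/4},  h = x·ν,  φ = k + h/2,  F = ∫G ds,  D = ∫φ²G ds.

Since h_s = −k x·τ, we have

(hG)_s = −φ (x·τ) G.  (3)

When φ = 0, the quantity hG is the first integral of Abresch and Langer [AL]. The vector field hGτ does not depend on the orientation. Its total flux at a triple junction is zero, because the three normals sum to zero. On trees, this yields a Łojasiewicz inequality in the spirit of [Si].

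**Lemma 4.** Let Γ be regular, with length ratios at most Λ and no cycle in B_{2L}, where L ≥ 2. Put ε = D^{1/2} + e^{−L²/8}.

(a) |h| ≤ Cε e^{|x|²/4} on Γ∩B_L.

(b) Let 0 < β < 1/3 and ε ≤ ε₀(Λ,β). Then either Γ∩B₁ lies within Cε of a line, or Γ∩B₁ is a tree with some number n of ends and

|F − n/2| ≤ C_β ε^{2−3β}.

*Proof.* Cut an edge at a point p ∈ B_L, possibly one of its endpoints. This divides the component of p in Γ∩B_{2L} into two parts. Let S be either part. Integrate (3) over S against a cutoff that equals 1 on B_L and is supported in B_{2L}. The vertex terms cancel, so

|hG|(p) ≤ ∫_S |φ||x|G + CL²e^{−L²/4}.  (4)

Cauchy–Schwarz gives (a).

Let ρ = |x|, and let ψ be the angle between the tangent line and the radial direction. Then |sin ψ| = |h|/ρ. At a vertex other than the origin, some edge has |sin ψ| ≥ √3/2. So in an annulus where |h| ≤ ρ/2, the network has no vertices and is transverse to the circles about 0.

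By (a), this holds for Cε ≤ ρ < 2. Hence every component of Γ∩B₁ meets B_{Cε}. Also ∫_{B₁}k² ≤ Cε². If B₁ contains no vertex, Lemma 1(c) gives the first alternative. Otherwise Lemma 1(b) shows that Γ∩B₁ is a tree, with n ends say.

Define R < L by e^{−R²/8} = ε^{1−β}. Suppose that 1 ≤ ρ ≤ R and |h| ≤ 1/4 on Γ∩B_ρ. Then Γ∩B_ρ is connected. So for |p| = ρ we may choose S in (4) to be disjoint from B_ρ. This gives

|h(p)| ≤ Cε(1+ρ)² e^{ρ²/8} ≤ Cε^β(1+R)² ≤ 1/8.  (5)

By continuity, (5) holds for all 1 ≤ ρ ≤ R.

In this annulus Γ consists of n radial graphs, with dρ ≤ ds ≤ (1+h²)dρ. Their Gaussian length is n∫₁^R G dρ + O(ε²R⁵). The Gaussian length outside B_R is O(Re^{−R²/4}).

In B₁ use the field Z = f(ρ)x/ρ, where f = G⁻¹∫₀^ρ G. It satisfies f′ − ρf/2 = 1 and f/ρ = 1 + O(ρ²). A direct computation gives

(G Z·τ)_s = G[1 + (f/ρ − 1)h²/ρ² + khf/ρ].

Integrate over Γ∩B₁. The vertex terms cancel, and cos ψ = 1 − O(ε²) at the n ends. Hence ∫_{Γ∩B₁}G = n∫₀¹G dρ + O(ε²).

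Since ∫₀^∞ G dρ = 1/2, adding the three contributions proves (b). ∎

**Theorem 5.** Let tame flows Γ^j on (a,b), with uniformly bounded length ratios, converge to μ and satisfy (∗). Let t₀ ∈ (a,b]. Suppose a fixed ball about x₀ contains no cycle of any Γ^j_t. Then each nonzero tangent flow of μ at (x₀,t₀) is, at negative times, a static line, triod or cross of multiplicity one.

This contains Theorem B(2). Under (S) it applies at every point.

*Proof.* Take (x₀,t₀) = (0,0), and let Θ > 0 be the Gaussian density there. Put σ = −log(−t). Let F_j(σ) and D_j(σ) be the quantities above for Γ^j_t/√(−t). Huisken's identity reads F_j′ = −D_j. The function E(σ) = lim_j F_j(σ) − Θ decreases to zero, and

lim_j ∫_{σ₁}^{σ₂} D_j dσ = E(σ₁) − E(σ₂).  (6)

Lemma 4 applies with L = ce^{σ/2}.

*Step 1: tangent flows are cones.* By (6) and Lemma 4(a), the rescaled flows satisfy ∬(h²+k²) → 0 on compact subsets of {t<0}. Here we let first j → ∞ and then the scale tend to zero. By (O), every tangent flow is static at negative times. Being self-similar, it is a stationary cone of n = 2Θ rays, counted with multiplicity.

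The set of tangent cones is compact and connected, being the limit set of the continuous curve of rescalings. By (O) and Proposition 2, a tangent cone close to a multiple line is a smooth limit of disjoint arcs near the origin. It is therefore itself a multiple line. So either all tangent cones are multiple lines, or none is.

*Step 2: all are multiple lines.* We use the familiar growth of the relative gap between sheets; compare [LW, BK]. Suppose Θ ≥ 2. By Proposition 2 and (∗), every sufficiently magnified rescaling of μ consists, in B₂₀₀ × [−1,−1/4], of Θ disjoint graphs over a line. Their C² norms are as small as we wish.

Let d(t) > 0 be the least distance between different sheets in the closed ball of radius 100√(−t). The difference w of two consecutive graphs solves w_t = a w_xx + b w_x, with 0 < a ≤ 1 and |b| ≤ 1/200. On |x| ≤ 99, compare w with the subsolution

d(−1) · (1 − (x² + 3(t+1))/99²).

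This gives d(−1/4) ≥ 0.7 d(−1). Thus d(t/4) ≥ 0.7 d(t) for all small |t|. Iteration contradicts d(t) ≤ 200√(−t). Hence Θ = 1.

*Step 3: decay when none is a line.* By compactness, the tangent cones stay a definite distance from all lines. So the first alternative of Lemma 4(b) is excluded when ε is small, σ is large and j is large. In the second alternative, the number of ends must be 2Θ.

Put D = liminf_j D_j. For every γ < 1 and almost every large σ, we obtain

E(σ) ≤ C_γ (D(σ) + e^{−σ})^γ.

This is trivial when D(σ) is not small. By (6) and Fatou's lemma,

E(σ) − E(σ+1) ≥ c E(σ+1)^{1/γ} − e^{−σ}.

Hence E = O(σ^{−γ/(1−γ)}). So E decays faster than every power of σ, which we write as E = O(σ^{−∞}).

*Step 4: polar graphs.* In the rescaled variable y = x/√(−t), with ρ = |y|, put

g(ρ) = 1/ρ − ρ + 2e^{ρ²/8},  W = {σ ≥ σ₀, g(ρ) ≤ 3σ²},

where σ₀ is large. The function g is convex, and g ≥ 1/ρ + ½e^{ρ²/8}. So the slices of W are annuli on which ρ ≥ 1/(3σ²) and e^{ρ²/8} ≤ 6σ².

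Given (y,σ) ∈ W, dilate the flows so that this point becomes Y = (y,−1). Put r = σ^{−3}. By (6), Step 3 and Lemma 4(a),

limsup_j ∬_{P_r(Y)} (h²+k²) = O(σ^{−∞}).

In B_r(y) we have |ν·y|/|y| ≤ (|h|+r)/|y|. Therefore limsup_j (𝒟+𝒯)(Y,r) = O(σ^{−2}), and Proposition 2 applies. It bounds the derivatives of k by powers of σ. Interpolation then gives |h|+|k| = O(σ^{−∞}) pointwise on the limit.

Together with (∗), this shows that in W the rescaled μ consists of n disjoint smooth graphs ω₁(ρ,σ) < … < ω_n(ρ,σ), where ω is the polar angle. They satisfy |ω_ρ| + |ω_ρρ| = O(σ^{−∞}), and they solve

ω_σ = (ω_ρρ + 2ω_ρ/ρ + ρω_ρ³)/(1+ρ²ω_ρ²) − ρω_ρ/2.

*Step 5: the graphs stay apart.* Let w = ω_{i+1} − ω_i > 0, with ω_{n+1} = ω₁+2π. Then w_σ = ℒw. The operator ℒ has no zeroth-order term, and its coefficients differ by O(σ^{−∞}) from those of

ℒ₀ = ∂_ρ² + (2/ρ − ρ/2)∂_ρ.

We compute

ℒ₀g + g = −1/(2ρ) − ρ/2 + (7/2 − ρ²/8)e^{ρ²/8} ≤ e^{5/2} < 13.

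On W, g′ and g″ are bounded by powers of σ. So ℒg ≤ 14 − g when σ₀ is large.

Set v = 1 + 14/σ − g/σ². Then

v_σ − ℒv ≤ (2/σ − 1) g/σ² ≤ 0,

and v ≤ 0 on the lateral boundary of W. Choose c > 0 with w ≥ cv at σ = σ₀. The maximum principle gives w ≥ cv throughout W. Hence liminf_{σ→∞} w(1,σ) ≥ c, and every tangent cone has n distinct rays.

*Step 6: classification.* By Lemma 4, such a cone is the limit in B₁ of regular trees with n ends and total curvature tending to zero. By Gauss–Bonnet, a complementary sector with p corners has limiting angle π − pπ/3. The rays are distinct, so p ≤ 2.

There are 3(n−2) corners in total. If n ≥ 4, at least two vertices are each adjacent to two ends, so at least two sectors have p = 1. Then 3(n−2) ≤ 2n−2, which forces n = 4. The angle formula gives the triod for n = 3 and the cross for n = 4. ∎

## 6. Crosses

The first lemma controls the flow before a flip. Its idea is due to Mantegazza, Novaga, Pluda and Schulze [MNPS, MNP2].

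**Lemma 6.** Suppose a regular flow is an H-tree in B₃, with vertices in B₁. Suppose it meets ∂B₃ at angles of at least π/4, with |k|+|k_s| ≤ C₀ there. Then y = ∫_{B₃}k² satisfies y′ ≤ C(1+y)³, where C depends only on C₀.

*Proof.* Put z = ∫k_s² and M = sup|k|. Each arm has length at least 1, so k² ≤ y + 2√(yz) on the arms. The three curvatures at a vertex sum to zero. This bounds k at the ends of the middle edge, and integrating (k²)_s along that edge gives M² ≤ C(y+√(yz)).

The tangential velocities at a vertex are linear combinations of the curvatures there. So the evolution of ∫k² in [INS, §8.1] gives

y′ ≤ −2z + yM² + CM³ + C.

Young's inequality finishes the proof. ∎

Next we show that a flip cannot be undone quickly. An *ε-cross* consists of four arcs from 0 to ∂B₂ whose tangents are within angle ε of the four rays of 𝖷. We *open it at scale* δ ≤ 1/8 as follows.

1. Remove its part in {|x₂| < δ}.
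2. Continue the loose ends inwards by segments at 30° to the horizontal. They meet in pairs at P^± = (0, ±2δ/3) + O(εδ).
3. Join P⁺ and P⁻ by an almost vertical arc that is vertical near its ends. Round the four remaining corners.

For small ε, the result is an open H-tree with |θ| ≤ π/6+ε, unchanged outside B_{2δ}. The upper and lower sectors together lose area at least δ²/2. For 𝖷 itself the loss before rounding is 4δ²/(3√3).

**Lemma 7.** There are ε₀, c > 0, depending only on Λ, such that the following holds for ε ≤ ε₀. Consider a tame flow on 0 ≤ t < t₁ ≤ c that is regular in B₂ for t > 0. Suppose that near ∂B₂ it always consists of four arcs with directions within ε of the rays of 𝖷. Suppose also that Γ₀∩B₂ is either an ε-cross opened at scale δ, or an ε-cross that flips at t = 0. In the second case put δ = 0.

Then |θ| ≤ π/6+ε in B₂, and

|P^±| ≤ C√(t+δ²),  |P⁺ − P⁻| ≥ c√(t+δ²).

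*Proof.* The function θ solves the heat equation on the edges, with θ_s = k. At a vertex, both the curvatures and the tangential velocities sum to zero. Hence ∫(|θ|−π/6−ε)₊³ ds is nonincreasing. It tends to zero as t ↓ 0, which proves the bound on θ.

It follows that the two upper arms form a graph over the x₁-axis. This graph lies below the upward cone with apex P⁺ and half-angle π/6−ε. The symmetric statement holds for the lower arms.

Let R ∈ (0,1/2] with R ≥ 4δ. By (F3) and (F1), there is c₁ > 0, independent of small ε, with the following property. For t ≤ c₁R², the flow in {0.6R ≤ |x| ≤ 2R} consists of four graphs close to the rays of 𝖷, with directions within 1/10 of theirs. In particular P^± ∈ B_{0.6R}.

Let a(t) be the area enclosed by the upper arms and the line x₂ = R, plus the area enclosed by the lower arms and the line x₂ = −R.

Between its two crossings of x₂ = R, the upper graph turns by at least 2π/3 − 1/5. Exactly π/3 of this turning occurs at P⁺, and the rest is ∫k. The same holds below. Therefore a′ ≤ −2(π/3 − 1/5) ≤ −1, and

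a(t) ≤ 2R²/√3 + CεR² − δ²/2 − t.

On the other hand, the two cones give

a(t) ≥ tan(π/6−ε)[(R−P₂⁺)² + (R+P₂⁻)²] ≥ 2R²/√3 − CεR² − 2R|P⁺−P⁻|.

Hence

2R|P⁺−P⁻| ≥ t + δ²/2 − CεR².

Take R = max(4δ, √(t/c₁)), and choose ε₀ and c small in terms of c₁. ∎

**Proposition 8 (compactness).** Assume (S).

(a) μ_t = H¹⌞Γ_t for a semiregular flow Γ_t. The convergence is smooth away from the crosses. Each cross is a limit of H-trees whose middle edges shrink to a point.

(b) If the sequence is constant, its flips do not accumulate at b. As t ↑ b, Γ_t converges to a semiregular network, in the manner described in (a).

*Proof.* By Theorem 5 and (F2), we need only consider a point of density 2, where the tangent flows are crosses. Translate it to (0,0). If its time is b, restrict what follows to t < 0.

Fix a small κ > 0. Rescale and rotate so that μ is very close to 𝖷 on a large compact subset of {t<0}, and let j be large.

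By monotonicity, the Gaussian ratios at small scales are close to 1 near the annulus {1 ≤ |x| ≤ 4}, on a fixed time interval about 0. So (F2) gives derivative bounds there that do not depend on κ. For |t| ≤ κ, the network Γ^j_t in this annulus thus consists of four arcs that are O(κ)-close to 𝖷 in C¹.

By the proof of Theorem 5, at some time in (−κ,−κ/2) the set Γ^j_t∩B₃ is an H-tree with ∫k² ≤ κ. Let t_j be the time of the next flip in B₃, with t_j = ∞ if there is none. Lemma 6 gives

∫_{Γ^j_t∩B₃} k² ≤ Cκ until time min(t_j, κ).  (7)

So the arms stay within C√κ of the directions of 𝖷. The 120° condition then forces the middle edge to separate the upper and lower sectors.

If t_j < κ, the network at time t_j is an ε₀-cross about the flip point, provided κ is small. Lemma 7 gives

|P⁺−P⁻| ≥ c√(t−t_j) for t_j < t < κ.  (8)

In particular, there is no second flip before time κ. A finite cover by such neighbourhoods proves the non-accumulation in (b).

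Repeating this description at smaller scales shows that both vertices tend to 0 when first j → ∞ and then t → 0. By (8), liminf t_j ≥ 0. The same attraction holds at every point of density 2. So each time slice of our neighbourhood contains at most one such point.

Elsewhere the convergence is smooth with multiplicity one. Together with the length ratio bound, this shows that μ_t = H¹⌞Γ_t, continuously in t.

Finally, the slice at time 0 is a limit of slices Γ^j_t with t < t_j and t → 0. By (7), these are H-trees bounded in W^{2,2}, and their middle edges shrink to a point. The limit is therefore a cross with W^{2,2} edges. ∎

**Proposition 9 (restarting).** Let Γ₀ be a slice of a semiregular flow, or a limit as in Proposition 8(b). Then the flow continues from Γ₀ as a regular flow on some interval (0,t₁). The continuation is continuous in measure and smooth across t = 0 away from the crosses. Each cross opens as in a flip.

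*Proof.* Open every cross at a small scale δ, and let Γ^δ_t be the maximal regular flow given by (F4).

Choose small balls about the crosses in which Γ₀ is a rescaled (ε₀/2)-cross. By (F3), Lemma 7 applies in these balls up to a time t₁ independent of δ. Away from the crosses, Γ₀ is regular. Its Gaussian ratios at small scales are therefore below 1.51 there. After decreasing t₁, (F2) gives uniform estimates in that region, including across t = 0. We may also assume that face areas stay bounded below up to time t₁.

Thus no edge shrinks to a point by time t₁. By Proposition 8(b) and (F4), Γ^δ_t exists up to time t₁.

Let δ → 0 and apply Proposition 8(a). By Lemma 7, the limit has no crosses for t > 0, and the new vertices tend to the crosses as t ↓ 0. Applying Lemma 7 in smaller balls, with smaller ε, gives limsup|θ| ≤ π/6 at each cross. ∎

**Proof of Theorem B(1).** Take a maximal tame extension, and suppose it ends at T < ∞. The face areas have limits at T. If all these limits are positive, (S) holds near T for the constant sequence. Propositions 8(b) and 9 then extend the flow tamely beyond T, a contradiction. ∎

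## 7. Arbitrary initial networks

### Approximation

Subdivide Γ₀ so that each bounded edge has two distinct endpoints and each unbounded edge is a smooth end. Take discs of radius 1/j about the vertices, with j large.

On each bounded edge, keep the subarc from its last exit from the first disc to its next entry into the second. These subarcs are disjoint. Replace them by fine inscribed polygons, erase loops, and trim them at the discs again. Keep the unbounded edges outside the discs.

In each disc, join the loose ends with total length O(1/j) in one of two ways:

- **(I)** by a single arc or trivalent tree;
- **(II)** by disjoint arcs and at most one triod.

Round the corners, and make the junctions straight with 120° angles. We obtain regular networks Γ^j with boundedly many edges. They agree with Γ₀ outside a fixed ball and lie within o(1) of Γ₀. Every limit of their length measures is at most H¹⌞Γ₀.

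Each edge has been replaced by a path in a neighbourhood shrinking to that edge. So corresponding cycles of Γ^j and Γ₀ eventually have the same mod 2 winding number about any point off Γ₀. Along a subsequence, each bounded face of Γ^j therefore converges in L¹ to a nonempty union of bounded faces of Γ₀. Unbounded faces are treated in the same way after adding a large circle. In particular,

liminf A(Γ^j) ≥ A(Γ₀).

In case (I), Euler's formula shows that the numbers of faces agree. So the faces of Γ^j converge to the individual faces of Γ₀.

By (F4), Theorem B(1) and (F1), the Γ^j generate tame flows that exist up to any given time less than A(Γ₀)/2π, for large j. A subsequence satisfies (S) on compact subintervals of (0, A(Γ₀)/2π). Proposition 8 gives a semiregular limit flow Γ_t.

**Lemma 10.** Suppose j_i → ∞ and t_i → 0, with t_i ≥ 0. Then the vertices of Γ^{j_i}_{t_i} accumulate only at vertices of Γ₀. Moreover Γ^{j_i}_{t_i} → Γ₀ as varifolds and in Hausdorff distance.

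*Proof.* By (F1), these networks lie within o(1) of Γ₀, and every limit μ of their length measures satisfies

μ ≤ H¹⌞Γ₀.  (9)

Suppose vertices converge to an interior point q of an edge. By the lower bound on face areas, a small fixed ball about q contains no cycle. So three edge-disjoint paths run from the vertex to the boundary of this ball. Their limits are nondegenerate subarcs of the edge, each containing q. Two of them share a nondegenerate subarc. By lower semicontinuity of length, μ ≥ 2H¹ on that subarc, contrary to (9).

The sequences were arbitrary. Hence, for large j and all small t, the vertices lie in any prescribed neighbourhood of the vertices of Γ₀.

Now let e be a compact subarc of the interior of an edge. By the Schoenflies theorem, there is a topological rectangle that meets Γ₀ only in e, with e joining its two short sides. For large j and small t, Γ^j_t has no vertex in the rectangle and avoids its long sides.

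The mod 2 number of crossings of the rectangle is therefore constant in t, and it is odd at t = 0. So Γ^{j_i}_{t_i} contains an arc joining the short sides.

These arcs converge to e in Hausdorff distance and, suitably oriented, as currents. By (9), their lengths converge to H¹(e). Reshetnyak's continuity theorem gives convergence as varifolds. Such subarcs e exhaust Γ₀ up to finitely many points, and (9) leaves no further mass. ∎

By a diagonal argument, Γ_t starts from Γ₀.

### Proof of Theorem A

Use (II). Fix disjoint neighbourhoods of the vertices of Γ₀. By Lemma 10, there is T > 0 such that, for t < T and large j, no vertex leaves its neighbourhood.

Each neighbourhood contains at most one vertex. So the flows Γ^j_t have no flips before time T. By Proposition 8(a), their limit has no crosses. Hence Γ_t is a regular flow on (0,T), homeomorphic to Γ^j for large j. If all vertices of Γ₀ have order at most three, then Γ^j is homeomorphic to Γ₀. ∎

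### Proof of Theorem C

Use (I). By Proposition 8(a), Γ_t is obtained topologically from a regular slice of Γ^j by contracting some middle edges. So it is connected and has the same faces. By (F1), these faces move continuously in L¹_loc from the faces of Γ₀.

At some small time less than δ, switch to the continuation given by Proposition 9 and Theorem B(1). It is tame until the first time T₁ at which the area of a face tends to zero. By (F1), T₁ ≥ A(Γ₀)/2π. If T₁ = ∞, we are done.

Otherwise choose regular times t_j ↑ T₁, and modify Γ_{t_j} as follows.

1. Delete an edge that separates a vanishing face from a surviving one. Repeat until all vanishing faces have been absorbed. Each deleted edge lies on a cycle, so connectedness is preserved.
2. Repeatedly delete edges that have a free end. This merges no faces.
3. Round the vertices of order two.

The resulting networks are regular or empty. Their faces differ by area o(1) from the surviving faces of Γ_{t_j}. So their tame flows satisfy (S) on a common time interval. By Proposition 8, a subsequence converges to a connected semiregular flow, which we place immediately after T₁.

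Its initial measure is at most lim_{t↑T₁} H¹⌞Γ_t, so the concatenation is a Brakke flow. By (F1), the surviving faces are continuous in L¹_loc across T₁.

Switch to a tame continuation before time T₁+δ, and repeat. Each repetition removes at least one bounded face, so the process ends after at most N repetitions. ∎
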